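# Planar first-passage percolation is noise sensitive

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the point-to-point passage time in first-passage percolation on $\mathbb Z^2$ is noise sensitive: resampling any fixed fraction of the weights produces an asymptotically independent passage time. This answers a question asked by Benjamini in 2011. We also prove that, in every direction, the fluctuations are of strictly larger order than $\sqrt{\log|x|}$. The results hold for weights bounded away from $0$ and $\infty$ with mass at most $1/2$ at their minimum. No assumption on the limit shape is made.

## 1. Introduction

Give the edges of $\mathbb Z^2$ independent weights $\omega_e$ with law $\mu$. Throughout, we assume that
$$
a\in\operatorname{supp}\mu\subset[a,b],\qquad 0<a<b<\infty,\qquad \mu(\{a\})\le 1/2 .
$$
This covers the uniform law on $\{a,b\}$ and every atomless law with compact support in $(0,\infty)$.

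Let $T(u,v)$ be the least weight of a path from $u$ to $v$, and write $T=T(0,x)$. Obtain $\omega^\varepsilon$ by resampling each weight independently with probability $\varepsilon$, and put $T^\varepsilon=T(\omega^\varepsilon)$.

**Theorem 1.** For every $\varepsilon\in(0,1]$, as $|x|\to\infty$,
$$
\operatorname{Corr}(T,T^\varepsilon)\to0
\quad\text{and}\quad
\sup_{t,t'}\big|\mathbb P(T>t,\,T^\varepsilon>t')-\mathbb P(T>t)\,\mathbb P(T>t')\big|\to0 .
$$

**Theorem 2.** For every $A>0$, as $|x|\to\infty$,
$$
\sup_t\mathbb P\big(|T-t|\le A\sqrt{\log|x|}\big)\to0 .
$$
In particular, $\operatorname{Var}T/\log|x|\to\infty$.

Thus the event that $T$ exceeds its median has probability tending to $1/2$ and is noise sensitive. The proofs give no useful rate of convergence, and we do not treat unbounded weights.

### Previous results

Benjamini, Kalai and Schramm [5] showed that a small sum of squared influences implies noise sensitivity. Keller and Kindler [13] made this quantitative, and Bouyrie [7] extended it to real-valued functions in a range of settings. In first-passage percolation the obstacle has been to verify the hypothesis.

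Benjamini's question, for weights uniform on $\{a,b\}$, is recorded by Ahlberg and de la Riva [3]. They proved the analogous statement for crossings of an $n\times n$ square by paths with vertical displacement at most $n^\alpha$, where $\alpha<1/22$. Dembin and Elboim [10] reached $\alpha<1/2$. They also treated unrestricted square crossings under an unproved curvature assumption. Decorrelation of $T$ at fixed noise is listed as open in [1]. Ahlberg, Hillairet and Toropova [2] proved it for the exactly solvable model of geometric last-passage percolation.

Fluctuation lower bounds of order $\sqrt{\log|x|}$ are due to Pemantle and Peres [16] and Newman and Piza [15]. Extensions and small-ball versions appear in [8, 9, 12]. Newman and Piza also obtain power-law bounds in directions where the limit shape is curved. To our knowledge, $\sqrt{\log|x|}$ was the best unconditional order in a prescribed direction, such as the coordinate axis.

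### The main estimate

Call $\varphi\in C^1(\mathbb R)$ *$s$-slow* if $\varphi'>0$ and $\log\varphi'$ is $(1/s)$-Lipschitz. We always take $s\ge2b$. Let $\gamma$ be a geodesic from $0$ to $x$, with ties broken by a fixed rule. Write
$$
f=\varphi(T),\qquad \Theta=\|\varphi'(T)\|_2,\qquad I_e=\mathbb E|f-f^e|,\qquad m(U)=\mathbb E[\varphi'(T);\ \gamma\text{ meets }U],
$$
where $f^e$ is the value of $f$ after resampling $\omega_e$.

**Theorem 3.** For every $\eta>0$ there are $N$, $s$ and $C_\eta$ such that, for every $x$ and every $s$-slow $\varphi$,
$$
\Big(\sum_U m(U)^2\Big)^{1/2}+\Big(\sum_e I_e^2\Big)^{1/2}\le\eta\sqrt{\operatorname{Var}f}+C_\eta\Theta .
$$
Here $U$ runs over the tiling of $\mathbb Z^2$ by $N\times N$ squares.

**Idea of the proof.** Reveal the weights in a disc by sweeping a line across it. If the variance is small, the weights behind the line say little about the point $Y$ where $\gamma$ crosses it. So resampling a strip behind the line is about as likely to lower the passage time to $Y$ as to raise it. By symmetry, the same is exactly true for $T$. The change in $T$ is at most the change in the passage time to $Y$, so the two changes nearly always have the same sign.

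This forces neighbouring strips to interact weakly. An entropy argument then shows that resampling a strip of width $r$ changes $T$ by at least $r^{2/5}$. Passage times are Lipschitz, so this change is shared by about $r^{2/5}$ neighbouring crossing points. Its normalised contribution to the variance is of order at least $(r^{2/5})^3/r$, which is unbounded.

Martingale lower bounds for the variance go back to [15]. Lemma 5 follows the perturbation arguments of [8, 9, 12], and the smoothing of influences by translation follows [6, 11]. The nested sections implicit in Step 5 below are akin to the monotone branching programs of [14].

### Results used

We use the Harris and Efron–Stein inequalities and the following two theorems.

**(AB)** (A consequence of Aizenman and Burchard [4].) Fix $\kappa\ge1$. In bond percolation on $\mathbb Z^2$ at $p=1/2$, the probability that $[-2n,2n]^2$ contains an open path with $n$ edges and diameter at least $n/\kappa$ tends to $0$.

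Let $P_\rho$ be the noise operator that keeps each coordinate with probability $\rho$ and resamples it otherwise. In the Hoeffding decomposition $g=\sum_Sg_S$, it multiplies $g_S$ by $\rho^{|S|}$. Let $\mathbb E_e$ denote averaging over coordinate $e$.

**(B)** (Bouyrie [7, Theorem 4.1].) Fix a finite probability space and $\rho\in(0,1)$. There is $\alpha\in(0,1)$ such that every function $g$ on any finite power of this space satisfies
$$
\operatorname{Var}(P_\rho g)\le7\Big(\sum_e\|g-\mathbb E_eg\|_1^2\Big)^\alpha(\operatorname{Var}g)^{1-\alpha}.
$$

## 2. Preliminaries

Constants $c,C>0$ may change from line to line and depend only on $\mu$, unless subscripts show otherwise. An edge is located at its midpoint. A Euclidean disc $B(z,R)$ also denotes the set of edges located in it.

Put $\kappa=2b/a$. A path is *taut* if each subpath with $k$ edges has its endpoints at distance at least $k/\kappa$. Geodesics are taut, because a geodesic from $u$ to $v$ with $k$ edges satisfies $ak\le b|u-v|_1$. Hence $T$ depends on finitely many weights. Also, $\gamma$ makes at most $\kappa R$ steps between its first and last visits to a set of diameter $R$.

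**Lemma 4.** There is $p>1/2$ with the following property. Suppose edges are open independently with probabilities at most $p$. Then the probability that some taut path with $k$ edges from a given vertex has fewer than $ck$ closed edges is at most $Ce^{-ck}$.

*Proof.* Tile the plane by $n\times n$ squares, and call a tile open if an open taut path with $n$ edges starts in it. Let $\theta>0$. By (AB) and continuity in $p$, we can choose $n$ and $p>1/2$ so that a tile is open with probability at most $\theta$. Tiles whose indices agree modulo $4$ are independent.

Cut a taut path with $k\ge n$ edges into $\lfloor k/n\rfloor$ pieces with $n$ edges, and record the tile where each piece starts. Successive tiles are equal or touch, and each tile occurs at most $2\kappa+1$ times. If fewer than $k/(4n)$ edges are closed, at least half the pieces are open. Then at least $c_\kappa k/n$ independent recorded tiles are open. A union bound over the sequence of tiles and this subset gives $18^{k/n}\theta^{c_\kappa k/n}$. Take $\theta$ small. ∎

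Fix $\delta>0$ and $\rho\in(0,1)$ with $\mu([a,a+2\delta])+\rho\le p$. Call $e$ *heavy* if $\omega_e>a+2\delta$. Lemma 4 applies with "closed" meaning heavy. It also applies after the noise $P_\rho$ has acted on any fixed configuration.

**Lemma 5.** Fix $A$ and $k$. Let $\mathcal C$ be a finite nonempty family of taut paths starting at $y$, each with at least $r$ edges. Let the edge set $S$ contain all but at most $k$ of the first $r$ edges of each path. Give $S$ independent weights with law $\mu$, fix the other weights, and let $X$ be the least weight of a path in $\mathcal C$. Then
$$
\sup_t\mathbb P(|X-t|\le A)\to0\qquad(r\to\infty),
$$
uniformly in $\mathcal C$, $S$ and the fixed weights.

*Proof.* Put $\theta=(\log r)^{-2/3}$ and $p_e=\theta/(1+|e-y|)$. Independently for each $e\in S\cap B(y,r)$, with probability $p_e$ replace $\omega_e$ by its minimum with a fresh sample. The new law of $\omega_e$ has density within $p_e$ of $1$ with respect to $\mu$. So the $\chi^2$-distance between the new and old product laws is at most $\exp(\sum p_e^2)-1=o(1)$.

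By Lemma 4, with probability $1-o(1)$ the following holds for every $j\in[\sqrt r,r]$: at least $cj-k$ of the first $j$ edges of the minimising path are heavy edges of $S$. Summation by parts shows that the sum of $p_e$ over these edges is at least $c\theta\log r\to\infty$. Each of them is lowered by at least $\delta$ with probability at least $p_e\,\mu([a,a+\delta])$, independently. So $X$ falls by more than $2A$ with probability $1-o(1)$.

Apply the operation $n$ times, with $n$ fixed. Each resulting value of $X$ has the original law up to $o(1)$ in total variation. With probability $1-o(1)$, at most one of them lies in $[t-A,t+A]$. Thus $n\,\mathbb P(|X-t|\le A)\le1+o(1)$, and $n$ is arbitrary. ∎

Define a linear operator acting on coordinate $e$ by
$$
\nabla_eg(\omega)=\int_{u<\omega_e}\big(g(\omega)-g(\omega^{e\to u})\big)\,\mu(du),
$$
where $\omega^{e\to u}$ is $\omega$ with the weight of $e$ set to $u$. Lowering a heavy edge of $\gamma$ to at most $a+\delta$ lowers $T$ by at least $\delta$. Together with Jensen's inequality, this gives
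$$
\varphi'(T)\mathbf 1\{e\in\gamma,\ e\text{ heavy}\}\le C\nabla_ef,
\qquad
\|\nabla_eg\|_2^2\le2\|g-\mathbb E_eg\|_2^2. \tag{1}
$$

Let $n_{v,h}$ be the indicator that $v\in\gamma$ and that $v$ is followed on $\gamma$ by $h$ edges, none of them heavy. Put $W_{v,h}=\varphi'(T)\,n_{v,h}$.

**Lemma 6.** For $h\ge0$,
$$
\Big(\sum_v\|P_\rho W_{v,h}\|_2^2\Big)^{1/2}\le Ce^{-ch}\big(\sqrt{\operatorname{Var}f}+\Theta\big).
$$

*Proof.* Let $Q=B(v,k+1)$, and let $A_{v,k}$ be the event that some taut path with $k$ edges from $v$ has no heavy edge. Follow $\gamma$ from $v$ to the next heavy edge or to $x$. By (1),
$$
W_{v,h}\le\sum_{k\ge h}\mathbf 1_{A_{v,k}}\Big(\varphi'(T)\mathbf 1_{|v-x|\le k}+C\sum_{e\in Q}\nabla_ef\Big).
$$
Write $P_\rho=P'P''$, where $P'$ acts inside $Q$ and $P''$ acts outside. By Lemma 4, $P'\mathbf 1_{A_{v,k}}\le Ce^{-ck}$ everywhere. Cauchy–Schwarz gives
$$
\|P_\rho(\mathbf 1_{A_{v,k}}g)\|_2=\|P'(\mathbf 1_{A_{v,k}}P''g)\|_2\le Ce^{-ck}\|P''g\|_2 .
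$$
For $e\in Q$, the operators $\nabla_e$ and $P''$ commute. Since $|Q|\le C(k+1)^2$,
$$
\sum_v\sum_{e\in Q}\|P''\nabla_ef\|_2^2
\le C(k+1)^2\sum_S|S|\,\rho^{2(|S|-|Q|)_+}\|f_S\|_2^2
\le C(k+1)^4\operatorname{Var}f .
$$
Sum over $k$ by the triangle inequality. The exponential absorbs the polynomial factors. ∎

The next lemma reveals everything needed to reach a disc, without revealing the disc itself.

**Lemma 7.** Fix a vertex $o$ and $R\ge1$. To each $z\in\mathbb Z^2$, with $B=B(z,R)$, one can associate a $\sigma$-field $\mathcal F_z^o$ and a random edge set $G_z^o$ such that:

1. $\mathcal F_z^o$ depends only on weights outside $B$, and it determines $G_z^o$ and the weights on $G_z^o$.
2. $G_z^o$ is disjoint from $B$ and contains $B(z,2R)\setminus B$.
3. Every geodesic from $o$ to a vertex of $B$ lies in $G_z^o\cup B$.
4. The numbers $\mathcal E_z^o=\big\|\mathbb E[f\mid\mathcal F_z^o,\omega_B]-\mathbb E[f\mid\mathcal F_z^o]\big\|_2^2$ satisfy $\sum_z\mathcal E_z^o\le CR^2\operatorname{Var}f$.

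*Proof.* Put $\widehat B=B(z,(3\kappa+2)R)$. Split the centres into at most $CR^2$ classes, in each of which the discs $\widehat B$ are disjoint. Fix a class.

Run Dijkstra's algorithm from $o$. It settles vertices in order of $T(o,\cdot)$ and reveals the edges at each vertex after settling it. For each $z$ in the class, interrupt the algorithm when it first settles a vertex $u\in B(z,R+1)$, before the edges at $u$ are revealed. Reveal $\widehat B\setminus B$. Let $\mathcal F_z^o$ be the history so far and $G_z^o$ the set of revealed edges. Then reveal $B$ in one step and resume.

No edge of $B$ is revealed before that step, so 1 and 2 hold.

For a vertex $y\in B$ we have $T(o,y)\le T(o,u)+6bR$. Let $v$ lie on a geodesic from $o$ to $y$. If $T(o,v)<T(o,u)$, then $v$ was settled before $u$. Otherwise $v$ is within $6bR/a=3\kappa R$ steps of $y$. This proves 3.

Within a class, the $\mathcal E_z^o$ are squared norms of increments of the Doob martingale of $f$ at distinct predictable times. Their sum is at most $\operatorname{Var}f$, which proves 4. ∎

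## 3. The estimate in one disc

Fix integers $h\ge1$ and $R\ge d\ge2h^3$, and a disc $B=B(z,R)$ containing neither $0$ nor $x$. Drop the subscript $z$, and put $\mathcal E=\mathcal E^0+\mathcal E^x$.

Let $T_-$ and $T_+$ be the values of $T$ when all weights in $B$ are set to $a$ and to $b$ respectively. Put
$$
w=\min_{[T_-,T_+]}\varphi' .
$$
Then $w\le\varphi'(T)$, and $w$ does not depend on the weights in $B$.

A *line* is an affine function $\ell(v)=\nu\cdot(v-z)-t$ with $|\nu|=1$. Geometrically, we identify it with its zero set. We give lines the measure $d\ell=d\nu\,dt/R$, where $d\nu$ is the uniform probability on the circle. This measure is invariant under $\ell\mapsto-\ell$ and under adding constants. We discard the null set of lines that take an integer value at a vertex or an edge. Define the strips
$$
S(u,v)=\{e\in B:\ u<\ell(e)<v\}.
$$

A line is *near* if $\gamma$ has an edge in $S(-d,d)$. It is *good* if there are $o\in\{0,x\}$ and a vertex $Y\in\gamma$ with the following properties. Here $\gamma^-$ is the part of $\gamma$ between $o$ and $Y$, and $\gamma^+$ is the rest.

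- **(G1)** $|\ell(Y)|\le h$ and $B(Y,d)\subset B$.
- **(G2)** $\gamma^-$ avoids $S(h,\infty)$, and $\gamma^+$ avoids $S(-\infty,-h)$.
- **(G3)** $\gamma$ has at most $r^2$ edges in $S(-r,r)$, for every integer $r\ge h$.
- **(G4)** Within $2h^3$ steps of $Y$, $\gamma$ has a heavy edge in $S(h,\infty)$ and a heavy edge in $S(-\infty,-h)$.

Choose $(o,Y)$ by a fixed rule that gives $\ell$ and $-\ell$ the same $Y$ and opposite endpoints $o$. Good lines are near. A line is *bad* if it is near but not good.

For a random variable or event $Z$ depending on $\ell$, write
$$
\langle Z\rangle=\int\mathbb E[wZ]\,d\ell .
$$
Exchanging the weights in a strip with an independent copy preserves $\langle\cdot\rangle$.

**Proposition 8.** There is an absolute constant $C_*$ with the following property. For all $\eta\in(0,1)$ and $h\ge1$ there is $d=d(\eta,h,\mu)$ such that, whenever $R\ge d$,
$$
\langle\text{good}\rangle\le C_*\langle\text{bad}\rangle+\eta\sqrt{\mathcal E}+\frac\eta R\,\mathbb E\big[w\,|\gamma\cap B|\big].
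$$

*Proof.* Put $\xi=10^{-6}$ and $M=1/\xi$. Choose an integer $L$, and then $\zeta>0$, so that
$$
(1-\xi)\Big[(1-3\xi)\log\frac{\xi\sqrt L}{4}-\log2\Big]\ge\Big(\frac12-3\xi\Big)\log L,
\qquad 20\zeta L+\frac{14\zeta}{\xi}\le\xi. \tag{2}
$$
Put $C_*=1/\zeta$ and $K=1/\eta$. Suppose the conclusion fails. Multiplying $\varphi$ by a constant, we may assume that
$$
\langle\text{good}\rangle=1,\qquad\langle\text{bad}\rangle\le\zeta,\qquad\mathcal E\le K^2,\qquad\mathbb E\big[w|\gamma\cap B|\big]\le KR. \tag{3}
$$
We derive a contradiction for the value of $d$ chosen in Step 2.

### Step 1. The crossing point is hard to predict

Let $\mathcal F_u^o$ be generated by $\mathcal F^o$ and the weights in $S(-\infty,u)$, and put $f_u^o=\mathbb E[f\mid\mathcal F_u^o]$. Orthogonality of martingale increments and integration in $t$ give
$$
\sum_o\int\|f_v^o-f_u^o\|_2^2\,d\ell=(v-u)\,\mathcal E/R\qquad(u<v). \tag{4}
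$$

Put $g_{o,y}=\mathbb E[w\mathbf 1\{\text{good, with endpoint }o\text{ and }Y=y\}\mid\mathcal F_h^o]$. For $e\in S(h,3h^3)$, put $\Delta_e=\mathbb E[f\mid\mathcal F_h^o,\omega_e]-f_h^o$. By (G4) and (1),
$$
\|g_{o,y}\|_2\le C\sum_{e\in S(h,3h^3),\ |e-y|\le2h^3}\|\Delta_e\|_2 .
$$
Bessel's inequality gives $\sum_e\|\Delta_e\|_2^2\le\|f_{3h^3}^o-f_h^o\|_2^2$. Hence (4) gives
$$
\int\sum_{o,y}\|g_{o,y}\|_2^2\,d\ell\le C_hK^2/R .
$$

The triples $(\ell,o,y)$ for which $y$ satisfies (G1) have total measure at most $ChR$. Suppose that for each such triple $V(\ell,o,y)$ is $\mathcal F_h^o$-measurable, with $L^2$ norm at most $\theta$. Then Cauchy–Schwarz gives
$$
\big|\langle\mathbf 1_{\rm good}\,V(\ell,o,Y)\rangle\big|\le C_hK\theta. \tag{5}
$$

### Step 2. A long range of unbiased scales

Fix such a triple. Let $\mathcal C$ be the family of taut paths from $o$ to $y$ in $G^o\cup S(-\infty,h)$ that satisfy the bounds in (G3). This family is determined by $\mathcal F^o$. Let $X=X(y)$ be the least weight of a path in $\mathcal C$, with $X=0$ if $\mathcal C$ is empty. On the good event, Lemma 7 shows that $\gamma^-$ belongs to the family for $(o,Y)$. So $X(Y)=T(o,Y)$.

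For an integer $r>h$, a superscript $r$ denotes resampling of $S(-r,-h)$. If $r\le d$, the last $r-h$ edges of any path in $\mathcal C$ lie in $S(-r,h)$, and all but at most $h^2$ of them lie in $S(-r,-h)$. Condition on the weights outside this strip and apply Lemma 5. For each $A$ we get
$$
\mathbb P(\mathcal C\ne\emptyset,\ |X^r-X|\le A)\le\psi_{A,h}(r), \tag{6}
$$
where $\psi_{A,h}(r)\to0$ as $r\to\infty$ and $\psi_{A,h}$ does not depend on $d$, $R$ or the triple.

Define
$$
\chi(u)=\operatorname{sgn}(u)\,(1+\mathbf 1_{|u|>1}),\qquad V_r=\mathbb E[\chi(X^r-X)\mid\omega].
$$
The function $\chi$ is odd, nondecreasing and integer-valued. The variable $V_r$ is $\mathcal F_h^o$-measurable. It has mean zero given the weights outside $S(-r,-h)$.

Let $r<r'\le d$. Setting the weights in $S(-r,-h)$ to $a$ changes $X$ by at most $br^2$ and leaves $X^{r'}$ unchanged. It turns $V_{r'}$ into a variable orthogonal to $V_r$. Therefore
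$$
|\mathbb E[V_rV_{r'}]|\le8\,\psi_{br^2+1,h}(r').
$$

Choose an integer $J$ with $C_hK\sqrt{5/J}\le\zeta$. Choose integers $n_1,\dots,n_J$ with $n_{j+1}>n_j^M$, growing so fast that the last bound is at most $1/J$ whenever $r\le n_j^M$ and $r'\ge n_{j+1}$. We take $n_1$ large in terms of $h$, $K$ and $\mu$, as required below. Set $d=2n_J^M$.

For any $r_j\in[n_j,n_j^M]$, the average of the $V_{r_j}$ has $L^2$ norm at most $\sqrt{5/J}$. By (5), the numbers $\langle\mathbf 1_{\rm good}V_{r_j}(Y)\rangle$ cannot all exceed $\zeta$. Hence there is $r_0\in\{n_1,\dots,n_J\}$ such that
$$
\big\langle\mathbf 1_{\rm good}\,\chi(X^r(Y)-X(Y))\big\rangle\le\zeta
\quad\text{for all integers }r\in[r_0,r_0^M]. \tag{7}
$$
Next apply (5) to $V=\mathbb P(\mathcal C\ne\emptyset,\ |X^r-X|\le1\mid\omega)$. By (6), if $n_1$ is large, the same values of $r$ satisfy
$$
\big\langle\text{good},\ |X^r(Y)-X(Y)|\le1\big\rangle\le\zeta. \tag{8}
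$$

### Step 3. The signs agree

Let $r\in[r_0,r_0^M]$. On the good event, $\gamma^+$ avoids the resampled strip, so
$$
T^r-T\le X^r(Y)-X(Y).
$$
If $\ell$ is not near, then all of $\gamma$ avoids the strip, so $T^r\le T$.

Define $Z=\chi(X^r(Y)-X(Y))$ on good lines, $Z=2$ on bad lines, and $Z=0$ otherwise. Then $Z-\chi(T^r-T)$ is a nonnegative integer. Exchangeability gives $\langle\chi(T^r-T)\rangle=0$, while (3) and (7) give $\langle Z\rangle\le3\zeta$. Thus $\langle Z\ne\chi(T^r-T)\rangle\le3\zeta$. With (3) and (8), this yields
$$
\langle\text{near},\ |T^r-T|\le1\rangle\le5\zeta, \tag{9}
$$
$$
\langle\text{not good},\ T^r\ne T\rangle\le4\zeta, \tag{10}
$$
$$
\langle\text{good},\ T^r<T,\ X^r(Y)\ge X(Y)\rangle\le3\zeta. \tag{11}
$$

### Step 4. Checkerboards are rare

Let $r,r'\in[r_0,r_0^M]$. Take two independent versions, numbered $0$ and $1$, of the weights in each of $S(-r,-h)$ and $S(h,r')$. Let $T_{ij}$ be the passage time with version $i$ of the first strip and version $j$ of the second, so that $T_{00}=T$. Call the event
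$$
\min(T_{00},T_{11})>\max(T_{01},T_{10})
$$
a *checkerboard*. We claim that
$$
\langle\text{checkerboard}\rangle\le20\zeta. \tag{12}
$$

Suppose that $T_{10}<T_{00}$ and $T_{01}<T_{00}$. Apply (10), and apply (11) to both $\ell$ and $-\ell$. Outside an event of measure $10\zeta$, the line is good and both of the following hold.

- After the first strip is resampled, some path from $o$ to $Y$ that avoids the second strip is cheaper than $\gamma^-$ was.
- After the second strip is resampled, some path from $Y$ to the other endpoint that avoids the first strip is cheaper than $\gamma^+$ was.

Concatenating these paths gives $T_{11}<T_{00}$. So checkerboards with $T_{11}\ge T_{00}$ have measure at most $10\zeta$. Exchanging versions $0$ and $1$ in both strips proves (12).

### Step 5. A wide strip produces large fluctuations

Put $u_j=2r_0L^j$. Let $n$ be the largest integer with $u_n+h\le r_0^M$. From now on,
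$$
r=u_n+h,\qquad S=S(-r,-h),\qquad\lambda=\lceil r^{2/5}\rceil .
$$
Let $\widetilde\omega$ be $\omega$ with $S$ resampled. Let $\mathcal O$ be generated by $\ell$ and the weights outside $S$. Let $\mathbb Q$ be the probability measure $\langle\,\cdot\ ;\ \ell\text{ is good for }\omega\rangle$. We will prove that
$$
\mathbb Q(|T^r-T|\le\lambda)\le44\xi+9\zeta. \tag{13}
$$

By (9), and by (10) with $\omega$ and $\widetilde\omega$ exchanged, the event that $\ell$ is good for $\omega$ but not for $\widetilde\omega$ has measure at most $9\zeta$. Let $E$ be any event, possibly depending on $\ell$ and on further independent samples. Exchangeability gives
$$
\mathbb Q(\widetilde\omega\in E)\le\langle\omega\in E\rangle,
\qquad
|\mathbb Q(\widetilde\omega\in E)-\mathbb Q(\omega\in E)|\le9\zeta. \tag{14}
$$

Put $\tau=\lfloor T(\widetilde\omega)\rfloor$. For $0\le j\le n$, divide $S$ into parallel strips of width $u_j$. Let $H_j$ be the average, over these strips $S'$, of the conditional entropy $H_{\mathbb Q}(\tau\mid\ell,\ \widetilde\omega\text{ outside }S')$.

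**Claim.** For $j<n$ we have $H_{j+1}-H_j\ge(\frac12-3\xi)\log L$.

Fix a strip $S'$ of width $u_{j+1}$, made of consecutive strips $S_1,\dots,S_L$ of width $u_j$. Let $\tau_k$ be the value of $\tau$ after resampling $S_k$. For $k<L$, split the part of $S'$ after $S_k$ into a *buffer* of width $2h$ and a *remainder*.

Condition on $\ell$ and on $\widetilde\omega$ outside $S'$. The weights of $\widetilde\omega$ in $S'$ are still independent with law $\mu$. Let $c_k$ be the conditional probability of a checkerboard for $S_k$ and its remainder. By (12), (14) and translation invariance of $d\ell$, we have $\mathbb E_{\mathbb Q}c_k\le20\zeta$.

If $\ell$ is good, all its translates by at most $u_n$ are near. So (9) and (14) give $\mathbb Q(\tau=\tau_k)\le14\zeta$.

Let $\tau'=\tau_k$ for an independent uniform $k\in\{1,\dots,L\}$. By Markov's inequality and (2), with probability at least $1-\xi$ the conditional law satisfies
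$$
\frac1L\sum_{k<L}c_k\le\frac1L,\qquad\mathbb P(\tau=\tau')\le\xi. \tag{15}
$$
We work under such a conditional law.

Fix $t$ and put $F=\mathbf 1\{\tau>t\}$. For $k<L$, condition further on $S_1,\dots,S_{k-1}$, on the buffer, and on two versions of $S_k$. Let $\alpha_k$ be the probability, over the remainder, that $F=1$ for the first version and $F=0$ for the second. Let $\beta_k$ be the probability of the reverse. Then
$$
\alpha_k+\beta_k\le|\alpha_k-\beta_k|+2\sqrt{\alpha_k\beta_k}.
$$
Taking two independent versions of the remainder shows that $\mathbb E[\alpha_k\beta_k]\le c_k$.

Let $F_k$ be the conditional expectation of $F$ given the weights in $S_1,\dots,S_k$. The difference $\alpha_k-\beta_k$ is the change, on resampling $S_k$, in the conditional expectation of $F$ given $S_1,\dots,S_k$ and the buffer. The buffer lies in $S_{k+1}$, so
$$
\sum_{k<L}\mathbb E(\alpha_k-\beta_k)^2\le2\sum_{k<L}\mathbb E(F_{k+1}-F_{k-1})^2\le4\operatorname{Var}F\le1 .
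$$
Averaging over $k$ and using (15), we obtain for every $t$
$$
\mathbb P(\mathbf 1_{\tau>t}\ne\mathbf 1_{\tau'>t})\le\frac1L+\frac3{\sqrt L}\le\frac4{\sqrt L}=:\theta. \tag{16}
$$

Start from the partition of the values of $\tau$ into single points. Keep merging neighbouring intervals whose union has probability at most $\theta/\xi$. When this stops, any two neighbours have total probability above $\theta/\xi$, so there are at most $2\xi/\theta$ cuts. Every interval that is not a single point has probability at most $\theta/\xi$.

By (15) and (16), with probability at least $1-3\xi$ the values $\tau$ and $\tau'$ are distinct and lie in the same interval. For independent variables with the same marginals, this event has probability at most $\theta/\xi$. Data processing for relative entropy now bounds the mutual information:
$$
I(\tau;\tau')\ge(1-3\xi)\log(\xi/\theta)-\log2 .
$$

Given the weights outside $S_k$, the variables $\tau$ and $\tau_k$ are independent. By data processing and convexity,
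$$
\frac1L\sum_kI(\tau;\ \widetilde\omega\text{ on }S'\setminus S_k)\ge\frac1L\sum_kI(\tau;\tau_k)\ge I(\tau;\tau').
$$
The left side is nonnegative whether or not (15) holds. Its average over the conditioning and over $S'$ is $H_{j+1}-H_j$. The claim follows from (2).

As $n_1\to\infty$, we have $n\log L=(1-\xi+o(1))\log r$. Since $H_0\ge0$, for large $n_1$ the claim gives
$$
H_{\mathbb Q}(\tau\mid\mathcal O)\ge\Big(\frac12-4\xi\Big)\log r. \tag{17}
$$

Resampling $e$ can increase $T$ only if $e\in\gamma$. So the Efron–Stein inequality and (3) give
$$
\mathbb E_{\mathbb Q}\operatorname{Var}(T(\widetilde\omega)\mid\mathcal O)\le b^2\langle|\gamma\cap S|\rangle\le b^2Kr. \tag{18}
$$

Divide $\mathbb Z$ into bins of $\lambda$ consecutive integers. Given $\mathcal O$, call a bin *popular* if $\tau$ lies in it with conditional probability at least $\xi$. Let $v$ be the $\mathbb Q$-probability that $\tau$ lies in a popular bin.

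Write $\bar T=\mathbb E[T(\widetilde\omega)\mid\mathcal O]$. Put $\pi(i)=\xi/(2\lambda)$ on popular bins, and $\pi(i)=c\,r^{-1/2}e^{-|i-\bar T|/\sqrt r}$ elsewhere. For a small absolute constant $c$, we have $\sum_i\pi(i)\le1$. By (18),
$$
H_{\mathbb Q}(\tau\mid\mathcal O)\le\mathbb E_{\mathbb Q}[-\log\pi(\tau)]\le\Big(\frac12-\frac v{10}\Big)\log r+C_K .
$$
Comparison with (17) gives $v\le41\xi$ for large $n_1$.

Suppose two independent resamplings of $S$ give passage times within $\lambda$ of each other. Then the integer part of the second lies in one of three bins determined by the first. This has probability at most $v+3\xi\le44\xi$. Now (14) gives (13).

### Step 6. Large fluctuations force a large variance

Call a good pair $(\ell,\omega)$ *typical* if, conditionally on it, the events
$$
E_+=\{T^r>T+\lambda\},\qquad E_-=\{T^r<T,\ X^r(Y)<X(Y)\}
$$
each have probability at least $0.32$, and their union has probability at least $0.99$.

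By (11) and (13), $\mathbb Q(E_+\cup E_-)\ge1-10^{-4}$. So the condition on the union fails with probability at most $0.01$.

A sample from any law on $\mathbb R$ has probability at least $1/3$ of landing at a point where both closed tails have mass at least $1/3$. By (14), with $\mathbb Q$-probability at least $1/3-9\zeta$, both $\{T^r\ge T\}$ and $\{T^r\le T\}$ have conditional probability at least $1/3$. Hence
$$
\mathbb Q(\text{typical})\ge1/4. \tag{19}
$$

For a vertex $y\in B$ with $|\ell(y)|\le h$, let $D_o(y)$ be the least weight of any path from $o$ to $y$ in $G^o\cup S(-\infty,h)$. Two such vertices can be joined within this edge set by a shortest lattice path: take the steps that decrease $\ell$ first, and use Lemma 7(2). Thus $D_o$ is $2b$-Lipschitz.

For each $\ell$, choose a $\lambda/(4b)$-net of these vertices. For large $n_1$, it can be chosen with at most $CR/\lambda$ points. It is empty outside a set of lines of measure at most $4$. For $y$ in the net, put
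$$
\Phi_{o,y}=\mathbb E[\operatorname{sgn}(D_o(y)-D_o^r(y))\mid\omega],\qquad k_{o,y}=\mathbb E[f\,\Phi_{o,y}\mid\mathcal O],
$$
with $\Phi_{o,y}=0$ if there is no path. These expectations refer to the product law, with $\ell$ fixed. The variable $\Phi_{o,y}$ is $\mathcal F_h^o$-measurable, bounded by $1$, and increasing in the weights of $S$. It has mean zero given $\mathcal O$. Therefore
$$
k_{o,y}=\int_{T_-}^{T_+}\varphi'(t)\,\mathbb E[\mathbf 1_{T>t}\,\Phi_{o,y}\mid\mathcal O]\,dt, \tag{20}
$$
and the integrand is nonnegative by Harris's inequality.

Fix a typical pair, with endpoint $o$ and crossing point $Y$. Take a net point $y$ within $\lambda/(4b)$ of $Y$. We have $D_o(Y)=X(Y)$ and
$$
T^r-T\le D_o^r(Y)-D_o(Y)\le X^r(Y)-X(Y).
$$
So the event $E=\{D_o^r(y)>D_o(Y)+\lambda/2\}$ contains $E_+$ and is disjoint from $E_-$. Its conditional probability $u$ therefore lies in $[0.32,0.68]$. By antisymmetry of the sign,
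$$
\mathbb E[\mathbf 1_E\,\Phi_{o,y}(\widetilde\omega)\mid\omega]=u(1-u)\ge0.21 .
$$
For $t\in(T,T+\lambda)$, the event $\{T^r>t\}$ agrees with $E$ on $E_+\cup E_-$. So the conditional expectation in (20) is at least $1/5$ on this interval. The interval lies in $[T_-,T_+]$, because $E_+$ has positive probability. Thus $k_{o,y}\ge w\lambda/5$.

This inequality is an $\mathcal O$-measurable condition. By (19), there are disjoint events $A_{o,y}\in\mathcal O$, indexed by $o$ and the net points, such that
$$
k_{o,y}\ge w\lambda/5\ \text{ on }A_{o,y},\qquad\int\sum_{o,y}\mathbb E[w;A_{o,y}]\,d\ell\ge\frac14 .
$$

Fix $\ell$ and $o$. Let $\mathcal G\subset\mathcal O$ be generated by $\mathcal F^o$ and the weights in $S(-\infty,h)\setminus S$. Write $f_h^o$ as the sum of the functions $\mathbb E[f\mathbf 1_{A_{o,y}}\mid\mathcal F_h^o]$ and the analogous function for the complement of $\bigcup_yA_{o,y}$.

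Given $\mathcal G$, all these summands are increasing in the weights of $S$. By Harris's inequality, the conditional variance of their sum is at least the sum of their conditional variances. Testing the summand indexed by $y$ against $\Phi_{o,y}$ gives
$$
\operatorname{Var}(f_h^o\mid\mathcal G)\ge\sum_y\mathbb E[k_{o,y}\mathbf 1_{A_{o,y}}\mid\mathcal G]^2 .
$$
Since $\mathcal F_{-r}^o\subset\mathcal G$, taking expectations and using Jensen's inequality yields
$$
\|f_h^o-f_{-r}^o\|_2^2\ge\frac{\lambda^2}{25}\sum_y\mathbb E[w;A_{o,y}]^2 .
$$

Sum over $o$ and integrate over $\ell$. The triples $(\ell,o,y)$ with $y$ in the net have total measure at most $CR/\lambda$. So (4) and Cauchy–Schwarz give
$$
\frac{(r+h)K^2}{R}\ge\frac{c\lambda^3}{R}.
$$
Since $\lambda^3\ge r^{6/5}$, this is false when $n_1$ is large. ∎

## 4. Proof of Theorem 3

It suffices to prove the theorem with $C\eta$ in place of $\eta$, for small $\eta$.

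Put $J=\lceil1/\eta\rceil$. Choose $h_1$ so that $h^{-1}+h^4e^{-ch}\le\eta$ for all $h\ge h_1$, with $c$ from Lemma 6. Given $h_j$, let $d_j=d(\eta,h_j,\mu)$ be given by Proposition 8. Then choose integers
$$
q_j\ge d_j/\eta,\qquad R_j\ge q_j/\eta,\qquad h_{j+1}\ge R_j/\eta,
$$
with $q_j$ and $h_{j+1}$ divisible by $h_j$. Set $N=h_{J+1}$. Take $s\ge8bN$ so large that $w\ge\varphi'(T)/2$ for every disc of radius at most $N$.

For a tile $U$, let $kU$ be the concentric square of side $kN$. Call $U$ *far* if it is at distance at least $10N$ from both $0$ and $x$. Let $b_j(z)$ be the $d\ell$-measure of the bad lines for $B(z,R_j)$, with parameters $h_j$ and $d_j$. The next lemma is deterministic.

**Lemma 9.** For every far tile $U$,
$$
\frac1J\sum_{j=1}^J\frac1{NR_j}\sum_{z\in3U}b_j(z)
\le C\eta\,\mathbf 1\{\gamma\text{ meets }5U\}+\frac CJ\sum_{j=1}^J\frac{h_j^4}{N}\sum_{v\in5U}n_{v,h_j}.
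$$

*Proof.* We may assume that $\gamma$ meets $5U$. A *$k$-block* is the part of $\gamma$ between steps $ik$ and $(i+1)k$, for an integer $i$. Let $\Gamma$ be a shortest union of consecutive $N$-blocks containing all visits to $5U$. It has at most $CN$ edges.

The *$h_j$-polygon* of a union of consecutive $h_j$-blocks is obtained by replacing each block by its chord. Let $\Lambda_j$ be the length of the $h_j$-polygon of $\Gamma$. Then
$$
CN\ge\Lambda_1\ge\dots\ge\Lambda_{J+1}\ge0 .
$$

Fix $j$, and drop it from $h,d,q,R$. We discard five classes of near lines. The *cost* of a class is its measure, summed over $z\in3U$ and divided by $NR$. At most $CNR$ centres have any near lines, and for each centre the near lines have measure at most $4$. Call a $q$-block *deep* if $B(v,d)\subset B$ for each of its vertices $v$.

*(i) Lines within distance $d$ of a $q$-block that meets $B$ but is not deep.* There are at most $CN/q$ relevant blocks. Each is in this position for at most $CRq$ centres, and then accounts for measure at most $Cq/R$. The cost is at most $Cq/R\le C\eta$.

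*(ii) Lines within distance $d$ of a deep block that miss its polygon.* Each block is deep for at most $CR^2$ centres, and then accounts for measure at most $2(d+h)/R$. The cost is at most $Cd/q\le C\eta$.

For each $z$, let $\Gamma_z$ be the shortest union of consecutive $h$-blocks containing $\gamma\cap B$. It has at most $CR$ edges. So each vertex lies in $\Gamma_z$ for at most $CR^2$ centres.

*(iii) Lines that cross the polygon of $\Gamma_z$ more than once.* Let $\operatorname{ex}(z)$ be the length of this polygon minus the length of its chord. The lines crossing a segment of length $u$ have measure $2u/(\pi R)$. Every line that crosses the chord also crosses the polygon. Hence this class has measure at most $\operatorname{ex}(z)/R$.

For at most $CR^2N/h_{j+1}$ centres, $\Gamma_z$ is not contained in one $h_{j+1}$-block. These centres cost at most $CR/h_{j+1}\le C\eta$.

The other $\Gamma_z$ are time intervals with overlap at most $CR^2$, so they split into at most $CR^2$ families of disjoint intervals. In each family, the triangle inequality gives $\sum\operatorname{ex}(z)\le\Lambda_j-\Lambda_{j+1}$. Their cost is thus at most $C(\Lambda_j-\Lambda_{j+1})/N$. Averaged over $j$, this is at most $C/J\le C\eta$.

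Every remaining near line crosses the polygon of $\Gamma_z$ exactly once, on a segment belonging to a deep block. Let $Y$ be the first vertex of that segment. Let $o$ be the endpoint of $\gamma$ on whose side the polygon has $\ell<0$. Then (G1) holds. Each edge of an $h$-block is at distance less than $h$ from the last vertex of that block, so (G2) holds too.

*(iv) Lines violating (G3).* We have $\int|\gamma\cap S(-2r,2r)|\,d\ell\le Cr$. So the lines for which this count exceeds $r^2$ have measure at most $C/r$. Summing over $r=2^ih$, $i\ge0$, gives a cost of at most $C/h\le C\eta$.

*(v) Remaining lines violating (G4).* Divide the $2h^3$ edges on either side of $Y$ into $2h^2$ runs of length $h$. All these edges lie in $B$. If every run contains a heavy edge, then (G2) and (G3) imply (G4). Otherwise $Y$ is within $2h^3$ steps of a vertex $v\in5U$ with $n_{v,h}=1$. Each such $v$ accounts for measure at most $Ch^4/R$, for at most $CR^2$ centres. The cost is at most $Ch^4N^{-1}\sum_{v\in5U}n_{v,h}$.

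All other near lines are good. ∎

### The bound on $m$

Suppose $\gamma$ meets a far tile $U$. Then at least $cNR_j$ centres $z\in3U$ lie within $R_j/2$ of $\gamma$. For each of them, $B(z,R_j)$ contains a subpath of $\gamma$ of diameter at least $R_j/3$, so the near lines have measure at least $c$. Therefore
$$
m(U)\le\frac C{NR_j}\sum_{z\in3U}\big(\langle\text{good}\rangle_{z,j}+\langle\text{bad}\rangle_{z,j}\big),
$$
where the subscripts refer to $B(z,R_j)$ with parameters $h_j,d_j$. We also have
$$
\sum_{z\in3U}|\gamma\cap B(z,R_j)|\le CNR_j^2\,\mathbf 1\{\gamma\text{ meets }5U\}.
$$
Apply Proposition 8, average over $j$, and use Lemma 9 and Cauchy–Schwarz. This gives
$$
m(U)\le C\eta\,m(5U)+\frac CJ\sum_j\bigg[h_j^4\Big(\sum_{v\in5U}(\mathbb EW_{v,h_j})^2\Big)^{1/2}+\eta\Big(R_j^{-2}\sum_{z\in3U}\mathcal E_{z,j}\Big)^{1/2}\bigg].
$$

A bounded number of tiles are not far, and each has $m(U)\le\Theta$. Take $\ell^2$ norms over tiles. Since $\mathbb EW\le\|P_\rho W\|_2$, Lemmas 6 and 7 give
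$$
\|m\|_2\le C\eta\|m\|_2+C\eta\sqrt{\operatorname{Var}f}+C\Theta .
$$
The constants do not depend on $\eta$, and $\|m\|_2$ is finite. So for small $\eta$,
$$
\|m\|_2\le C\eta\sqrt{\operatorname{Var}f}+C\Theta. \tag{21}
$$

### The bound on influences

Since $f$ is increasing,
$$
I_e=2\,\mathbb E[f\,\varsigma(\omega_e)],\qquad\text{where }\varsigma(t)=\int\operatorname{sgn}(t-u)\,\mu(du).
$$
The variables $\varsigma(\omega_e)$ are orthogonal and have norm at most $1$. For $u\in\{0,\dots,N-1\}^2$, we have $|T(-u,x-u)-T|\le4bN$. Bessel's inequality gives
$$
\sum_e(I_{e+u}-I_e)^2\le4\,\|\varphi(T(-u,x-u))-f\|_2^2\le CN^2\Theta^2 .
$$
Let $\bar I_e$ be the average of $I_{e+u}$ over these $u$. Then $\|I-\bar I\|_2\le CN\Theta$.

Next,
$$
I_e=2\,\mathbb E(f^e-f)_+\le4b\,\mathbb E[\varphi'(T);\ e\in\gamma],
$$
and $\gamma$ has at most $CN$ vertices in any tile. So $\bar I_e$ is at most $C/N$ times the sum of $m(U)$ over the tiles within distance $2N$ of $e$. Hence $\|\bar I\|_2\le C\|m\|_2$. Together with (21), this proves Theorem 3. ∎

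## 5. Proofs of Theorems 1 and 2

The logistic function $\varphi_{s,t}(u)=(1+e^{-(u-t)/s})^{-1}$ is $s$-slow. Its derivative is at most $1/s$ everywhere, and at least $1/(6s)$ on $[t-s,t+s]$.

*Proof of Theorem 2.* Fix $\eta>0$. For large $|x|$, Theorem 3 applies to $\varphi=\varphi_{s,t}$ with $s=A\sqrt{\log|x|}$, and gives $\|m\|_2\le\eta+C_\eta/s$.

For $1\le k\le|x|/(2N)-1$, the geodesic meets one of the $8k$ tiles in the $k$-th ring around the tile of the origin. Cauchy–Schwarz in each ring gives, for large $|x|$,
$$
\|m\|_2\ge c\sqrt{\log|x|}\ \mathbb E\varphi'(T)\ge\frac c{6A}\,\mathbb P(|T-t|\le s),
$$
with $c$ absolute. Both bounds are uniform in $t$. Let $|x|\to\infty$ and then $\eta\to0$. ∎

*Proof of Theorem 1.* Consider a sequence $f_n=\varphi_n(T(0,x_n))$, where $\varphi_n$ is $s_n$-slow. Suppose that $s_n\to\infty$, $\operatorname{Var}f_n\le1$ and $\Theta_n\to0$. We claim that
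$$
\operatorname{Cov}(f_n(\omega),f_n(\omega^\varepsilon))\to0. \tag{22}
$$

Theorem 3 gives $\sum_eI_e(f_n)^2\to0$. To apply (B), we discretise the weights. Partition $[a,b]$ into finitely many intervals of length at most $\theta$. Let $\Pi_e$ average $\omega_e$ over the interval that contains it, and put $\Pi=\prod_e\Pi_e$. These projections commute with $P_\rho$ and with every $\mathbb E_e$. In particular,
$$
\|\Pi f_n-\mathbb E_e\Pi f_n\|_1\le I_e(f_n).
$$
So (B) gives $\operatorname{Var}(P_\rho\Pi f_n)\to0$.

Let $v(e)$ be an endpoint of $e$. Raising $\omega_e$ can change $T$ only if $e$ lies on the geodesic of the lower configuration. Hence
$$
|f_n-\Pi_ef_n|\le2\theta\,(W_{v(e),0}+\Pi_eW_{v(e),0}).
$$
Lemma 6 now gives
$$
\|P_\rho(f_n-\Pi f_n)\|_2^2\le\sum_e\|P_\rho(f_n-\Pi_ef_n)\|_2^2\le C\theta^2(1+\Theta_n)^2 .
$$
Since $\theta$ is arbitrary, $\operatorname{Var}(P_\rho f_n)\to0$. For every $k$,
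$$
0\le\operatorname{Cov}(f_n(\omega),f_n(\omega^\varepsilon))=\sum_{S\ne\emptyset}(1-\varepsilon)^{|S|}\|(f_n)_S\|_2^2\le\rho^{-2k}\operatorname{Var}(P_\rho f_n)+(1-\varepsilon)^k .
$$
This proves (22).

Now let $|x_n|\to\infty$. By Theorem 2, the functions $\varphi_n(u)=u/\sqrt{\operatorname{Var}T(0,x_n)}$ satisfy the hypotheses of (22). This gives $\operatorname{Corr}(T,T^\varepsilon)\to0$.

Next take any thresholds $t_n$, and put $\varphi_n=\varphi_{s_n,t_n}$ with $s_n=(\log|x_n|)^{1/4}$. Then (22) applies, and Theorem 2 gives $\|f_n-\mathbf 1_{T>t_n}\|_2\to0$. Hence
$$
\sup_t\operatorname{Cov}(\mathbf 1_{T>t},\mathbf 1_{T^\varepsilon>t})\to0 .
$$
The form $(g,g')\mapsto\operatorname{Cov}(g(\omega),g'(\omega^\varepsilon))$ is positive semidefinite, so Cauchy–Schwarz extends this to two different thresholds. ∎
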